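\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zloc}{\mathbb{Z}_{(p)}}
\newcommand{\Zpr}{\mathbb{Z}/p^r}
\newcommand{\Ops}{\mathcal{H}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\rK}{\widetilde{K}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\ad}{\mathrm{ad}}

\title{Orders of torsion in homotopy groups\\ via Goodwillie calculus and $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that if $X$ is a simply connected, rationally elliptic finite $CW$-complex, then at every prime $p$ the orders of the $p$-torsion classes in $\pi_N(X)$ are bounded by a polynomial in $N$. Without ellipticity they can grow exponentially. We then show that, for $p$ odd, every rationally hyperbolic finite suspension with no $p$-torsion in its homology is $\Zpr$-hyperbolic for all $r$. This proves a conjecture of Huang and Theriault for these spaces, which include the suspended complex Grassmannians.
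\end{abstract}

\section{Introduction}

Simply connected finite $CW$-complexes fall into two classes \cite[Chapter 33]{FHT}. The \emph{rationally elliptic} ones have only finitely many nonzero rational homotopy groups. The others, called \emph{rationally hyperbolic}, have rational homotopy of exponential growth. This paper asks how the dichotomy affects the orders of the torsion classes in the homotopy groups. We measure these in two ways.

\begin{definition}
For a prime $p$ and a finitely generated abelian group $A$, let $\exp_p(A)$ be the largest order of a $p$-primary torsion element of $A$.
\end{definition}

\begin{definition}[Huang--Wu \cite{HW}]
Fix a prime $p$ and an integer $r\geq 1$, and write $t_N$ for the number of $\Zpr$-summands in $\bigoplus_{i\leq N}\pi_i(X)$. The space $X$ is \emph{$\Zpr$-hyperbolic} if $\liminf_N \ln(t_N)/N>0$. It is \emph{$p$-hyperbolic} if the same holds when summands of all orders $p^r$ are counted together.
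\end{definition}

Moore's conjecture predicts that $\exp_p(\pi_N(X))$ is bounded in $N$ exactly when $X$ is rationally elliptic. McGibbon and Wilkerson \cite{MW} proved that an elliptic complex has such a bound at all but finitely many primes. At the remaining primes the problem is difficult even for \emph{torsion complexes}, by which we mean simply connected finite complexes with finite reduced homology. Barratt \cite{Bar} showed that $\exp_p(\pi_N(X))$ grows at most polynomially in $N$ if $X$ is a suspension whose identity map has finite order. For a general torsion complex, the best bound we know in the literature is exponential in $N$; see Burklund and Senger \cite[Appendix A]{BS}. We extend the polynomial bound to all elliptic complexes.

\begin{theorem}\label{elliptic}
Let $X$ be a simply connected, rationally elliptic finite $CW$-complex, and let $p$ be any prime. There are constants $C$ and $\nu$ such that
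$$\exp_p(\pi_N(X))\leq CN^{\nu}\quad\text{for all } N\geq 2.$$
\end{theorem}

Thus a $\Zpr$-summand cannot occur until the degree is exponentially large in $r$. Ellipticity is needed: Example \ref{fails} gives a finite complex with a class of order $p^k$ in degree $2k+7$ for every $k\geq 1$. The proof gives $\nu=0$ at all but finitely many primes, which recovers the bound of McGibbon and Wilkerson. At the other primes we make no claim of boundedness.

On the hyperbolic side, Huang and Theriault conjecture that a rationally hyperbolic complex is $\Zpr$-hyperbolic for all $p$ and $r$ \cite[Conjecture 1.6]{HT}. Boyde \cite{BoyK} proved this for a wedge of two spheres. Further cases have been found by retracting such a wedge off a given space after looping, usually away from a finite set of primes \cite{HT,Hua,BCHST}. A criterion using Moore spaces is given in \cite{BoyH}.

The methods that work at small primes without a retract have not controlled the exact order of a summand. Selick \cite{Sel} used $K$-theory to show that hyperbolic suspensions with torsion-free homology have torsion of unbounded order. Building on this, Boyde \cite[Theorem 1.4]{BoyK} gave a $K$-theory criterion for a suspension to be $p$-hyperbolic at an odd prime, which was made quantitative in \cite{BoyHua}. He asked whether its conclusion can be improved to $\Zpr$-hyperbolicity for all $r$. Our second result shows that it can when the homology has no $p$-torsion, and that the criterion is then unnecessary.

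\begin{theorem}\label{hyperbolic}
Let $p$ be an odd prime. Let $X$ be a connected finite $CW$-complex such that $\rH_*(X;\Zloc)$ is free of rank at least two. Then $\Sigma X$ is $\Zpr$-hyperbolic for every $r\geq 1$.
\end{theorem}

The condition on the rank says precisely that $\Sigma X$ is rationally hyperbolic. So Theorem \ref{hyperbolic} proves the Huang--Theriault conjecture at every odd prime for torsion-free finite suspensions. We do not treat the prime $2$, or spaces with $p$-torsion in their homology. The following spaces, shown to be $p$-hyperbolic in \cite{BoyK}, are now $\Zpr$-hyperbolic for all odd $p$ and all $r$:
\begin{itemize}
\item $\Sigma\mathbb{C}P^n$ for $n\geq 2$, and $\Sigma\mathrm{Gr}_{k,n}$ for $n\geq 3$ and $0<k<n$;
\item the suspended Milnor hypersurfaces $\Sigma H_{m,n}$ for $m\geq 2$ and $n\geq 3$;
\item $\Sigma U(n)$ for $n\geq 3$.
\end{itemize}

Like \cite{BS}, the proof of Theorem \ref{elliptic} uses the Goodwillie tower. About $N$ of its layers contribute to $\pi_N$, and bounding each in turn gives an exponential estimate. The new point is that a class in the image of the suspension map can only be detected in a layer indexed by a power of $p$, so only about $\log_p N$ layers matter. This was suggested by the theorem of Selick and Wu \cite{SW} that Lie powers of length not a power of $p$ split naturally off a tensor algebra. Every class in $\pi_*(X)$ comes from a suspension class in $\pi_*(\Sigma\Omega X)$, which lets us apply it to spaces that are not suspensions.

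For Theorem \ref{hyperbolic}, we construct operators $a$ and $b$ on the $K$-homology of the smash powers of $X$ such that $(\psi-1)a=p^rb$ and $ab$ is nonzero mod $p$, where $\psi$ is an Adams operation. The first condition produces a homotopy class killed by $p^r$. The second shows that it generates a $\Zpr$-summand. The operators are built by induction on $r$, taking $p$-th powers as in Browder's work on the Bockstein spectral sequence \cite{Bro}. Detecting composites with Samelson products by the $e$-invariant is the method of \cite{Sel,BoyK}.

Section \ref{apps} gives applications, and Section \ref{prelims} states the main results that we quote. Theorem \ref{elliptic} is proved in Section \ref{ellSection}. Sections \ref{opSection} and \ref{mainSection} prove Theorem \ref{hyperbolic}, and do not depend on Section \ref{ellSection}.

\section{Applications}\label{apps}

\subsection{Polynomial bounds}

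\begin{example}
Theorem \ref{elliptic} puts no condition on the torsion in homology. It applies, for instance, to every simply connected finite complex with the rational cohomology ring of a point, a sphere, a compact Lie group or a complex projective space.
\end{example}

The main step of the proof, Theorem \ref{suspBound}, also applies to some infinite complexes.

\begin{example}
Let $G$ be a finite perfect group whose Sylow $p$-subgroups have order $p^\nu$. Then the plus construction satisfies $\exp_p(\pi_N(BG^+))\leq (pN)^\nu$.

To see this we use a transfer argument; compare Levi \cite{LevMem}. The space $Y=\Omega BG^+$ is a regular $G$-cover of the acyclic fibre $A$ of $BG\to BG^+$. The group $G$ acts on the connected loop space $Y$ by translations, so each deck transformation is homotopic to the identity. Hence the projection $\Sigma^\infty_+Y\to\Sigma^\infty_+A$ followed by the transfer is multiplication by $|G|$. Since $A$ is acyclic, $|G|$ kills the identity of $\Sigma^\infty Y$, and Theorem \ref{suspBound} applies.
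\end{example}

\subsection{A hyperbolic complex with no polynomial bound}

The next example encodes a finitely presented algebra in a finite complex, in the manner of Anick \cite{Ani}.

\begin{example}\label{fails}
Let $W$ be a wedge of three $3$-spheres, and put $T=H_*(\Omega W)=\Z\langle a,x,y\rangle$. Let
$$A=T/(ay,\ yx-pxy).$$
The only relations involving the words $w_i=ax^iyx^{k-i}$, for $0\leq i\leq k$, are $w_0=0$ and $w_i=pw_{i+1}$. So $w_k$ has order $p^k$ in $A$.

The bimodule $A$ is a module over $U=T\otimes T=H_*(\Omega(W\times W))$, with one generator and five homogeneous relations. Whitehead products with the six spheres of $W\times W$ make $\pi_*((W\times W)\vee S^3)$ a $U$-module. Form $Z$ by attaching five cells to impose the same relations on the inclusion of the last sphere.

The retraction onto $W\times W$ extends over $Z$. If $F$ is its homotopy fibre, then $\pi_*(F)\subset\pi_*(Z)$, and we have a map $A\to\pi_{*+3}(F)$. Up to a uniform sign, the Hurewicz map carries the Whitehead product action to the holonomy action of $U$. It follows that $\rH_{*}(F)$ is the homology of the presentation $U^5\to U$ of $A$, and that the composite $A\to H_{*+3}(F)$ is injective. Hence $\pi_{2k+7}(Z)$ contains a class of order $p^k$.
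\end{example}

\subsection{Torsion-free suspensions}

\begin{example}
Let $X$ be a connected finite complex with cells only in even dimensions, at least two of them of positive dimension. By Theorem \ref{hyperbolic}, $\Sigma^nX$ is $\Zpr$-hyperbolic for all $n\geq1$, all odd $p$ and all $r$. This covers the projective spaces, Grassmannians and Milnor hypersurfaces of the introduction, and all complex flag manifolds of complex dimension at least two. It also covers $\Sigma\mathbb{H}P^2$ at the prime $3$. The conclusion holds for $X=U(k)$ and $X=Sp(k)$ with $k\geq2$ as well, since their homology is torsion-free.
\end{example}

\section{Preliminary results}\label{prelims}

\subsection{The Goodwillie tower and exponents of spheres}

\begin{theorem}[\cite{Goo,Joh,AM}]\label{tower}
For a pointed space $Z$ there is a natural tower
$$Z\to\dots\to P_2(Z)\to P_1(Z)\to P_0(Z)=*.$$
The fibre of $P_d(Z)\to P_{d-1}(Z)$ is naturally equivalent to
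$$D_d(Z)=\Omega^\infty\big(\partial_d\wedge(\Sigma^\infty Z)^{\wedge d}\big)_{h\Sigma_d},$$
where $\partial_d$ is non-equivariantly a finite wedge of $(1-d)$-spheres. If $Z$ is simply connected, then $\pi_N(Z)\to\pi_N(P_d(Z))$ is injective for $N\leq d+1$. \qed
\end{theorem}

Let $w$ be a basic product in two letters, containing the first $w_1$ times and the second $w_2$ times. Write $|w|=w_1+w_2$ and $Y^w=Y_1^{\wedge w_1}\wedge Y_2^{\wedge w_2}$. The following form of the Hilton--Milnor theorem is due to Brantner and Heuts, who refined a result of Arone and Kankaanrinta on the layers.

\begin{theorem}[\cite{BH}]\label{HM}
For pointed connected spaces $Y_1$ and $Y_2$, the natural Hilton--Milnor equivalence $\prod_w\Omega\Sigma Y^w\to\Omega(\Sigma Y_1\vee\Sigma Y_2)$ refines to a natural equivalence of towers
$$\prod_w\Omega P_{\lfloor d/|w|\rfloor}(\Sigma Y^w)\longrightarrow\Omega P_d(\Sigma Y_1\vee\Sigma Y_2).$$
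The products are weak products over all basic products $w$. \qed
\end{theorem}

\begin{theorem}[\cite{Jam,Tod}]\label{spheres}
For fixed $n$ and $p$, the numbers $\exp_p(\pi_N(S^n))$ are bounded in $N$. \qed
\end{theorem}

\subsection{Realizing classes in $K$-homology}\label{Kprelims}

Let $p$ be odd, and let $K$ be $p$-local complex $K$-theory, with Bott class $\beta\in\pi_2(K)$. Fix a positive integer $g$ generating $(\Z/p^2)^\times$, and let $\psi$ be the stable Adams operation $\psi^g$. It is multiplicative, and $\psi(\beta)=g\beta$.

Let $W$ be a finite complex. By work of Miller \cite{Mil} and Bousfield \cite[Section 4]{Bou}, the $K$-localization of $\Sigma^\infty W\wedge S/p^r$ is both the telescope of the Adams self-map and the fibre of $\psi-1$ on $K\wedge W\wedge S/p^r$. A power of the Adams map induces multiplication by a power of $\beta$. We use these facts in the following form.

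\begin{theorem}\label{realize}
Let $z\in\rK_n(W;\Zpr)$ be fixed by $\psi$, and let $q$ be a positive integer. For some positive multiple $t$ of $q$, the class $\beta^tz$ is the Hurewicz image of an element of the stable homotopy group $\pi^S_{n+2t}(W;\Zpr)$. \qed
\end{theorem}

\section{Proof of Theorem \ref{elliptic}}\label{ellSection}

We first bound the orders of suspension classes, and deduce Theorem \ref{elliptic} for torsion complexes. The general case then follows by constructions in rational homotopy theory. In this section $p$ is any prime.

\subsection{The Goodwillie filtration of a suspension class}

A \emph{suspension class} is an element of the image of $\pi_{N-1}(Y)\to\pi_N(\Sigma Y)$, where $N\geq2$.

\begin{theorem}\label{suspBound}
Let $Y$ be a connected $CW$-complex of finite type. Suppose that the identity of $\Sigma^\infty Y$ is killed by a positive integer $m$, and let $p^\nu$ be the largest power of $p$ dividing $m$. Then every $p$-primary suspension class in $\pi_N(\Sigma Y)$ has order at most $(pN)^\nu$. In particular, if $Y\simeq\Omega Z$ then $\exp_p(\pi_N(Z))\leq(pN)^\nu$.
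\end{theorem}

Fix such a $Y$. Its reduced homology groups are finite, so the homotopy groups of $\Sigma Y$ and of each $D_d(\Sigma Y)$ are finite. For the rest of this subsection we localize all homotopy groups at $p$. Put
$$F^d=\ker\big(\pi_N(\Sigma Y)\to\pi_N(P_{d-1}(\Sigma Y))\big).$$
Then $F^1=\pi_N(\Sigma Y)$, and $F^d=0$ for $d\geq N$. The quotient $F^d/F^{d+1}$ embeds in the image of $\pi_N(D_d(\Sigma Y))\to\pi_N(P_d(\Sigma Y))$.

\begin{lemma}\label{raise}
If $\gamma\in F^d$ is a suspension class, then $m\gamma\in F^{d+1}$.
\end{lemma}

\begin{proof}
Let $[m]:\Sigma Y\to\Sigma Y$ have degree $m$ on the suspension coordinate. It is stably null, so it induces the null map on $D_d(\Sigma Y)$. It therefore carries $F^d$ into $F^{d+1}$. Since $\gamma$ is a suspension, $[m]\circ\gamma=m\gamma$.
\end{proof}

\begin{lemma}\label{ppower}
If $\gamma\in F^d$ is a suspension class and $d$ is not a power of $p$, then $\gamma\in F^{d+1}$.
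\end{lemma}

\begin{proof}
Choose $0<i<d$ with $\binom{d}{i}$ prime to $p$. In the Hilton--Milnor decomposition, let $\epsilon$ be the self-map which is the identity on the factors with $w_1/|w|=i/d$ and is constant on the others. By Theorem \ref{HM}, it gives a self-map of $\Omega(\Sigma Y_1\vee\Sigma Y_2)$ and of its tower, natural in $Y_1$ and $Y_2$.

We first identify $\epsilon$ on the $d$-th layer. Write $E_j=\Sigma^\infty\Sigma Y_j$. Expanding $(E_1\vee E_2)^{\wedge d}$ according to the number $j$ of copies of $E_1$ writes $\Omega D_d(\Sigma Y_1\vee\Sigma Y_2)$ as a product of functors $G_j$, for $0\leq j\leq d$. The functor $G_j$ is homogeneous of degree $j$ in $Y_1$ and of degree $d-j$ in $Y_2$. In the Hilton--Milnor decomposition, $w$ contributes to this layer only if $|w|$ divides $d$. Its contribution is then $\Omega D_{d/|w|}(\Sigma Y^w)$, which is homogeneous of bidegree $(w_1d/|w|,\,w_2d/|w|)$.

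Natural maps between $d$-homogeneous functors are infinite loop maps \cite{Goo}, so we may compare the two decompositions factor by factor. A natural map between functors of different bidegrees, both of total degree $d$, is null. Indeed, in one of the variables the source has greater degree than the target, and the map factors through a trivial excisive approximation of the source in that variable. Hence $\epsilon$ acts on the $d$-th layer as the projection onto $G_i$.

Now take $Y_1=Y_2=Y$ and $E=\Sigma^\infty\Sigma Y$. Let $\theta$ be the composite
$$\Omega\Sigma Y\xrightarrow{\ \Omega(\mathrm{pinch})\ }\Omega(\Sigma Y\vee\Sigma Y)\xrightarrow{\ \epsilon\ }\Omega(\Sigma Y\vee\Sigma Y)\xrightarrow{\ \Omega(\mathrm{fold})\ }\Omega\Sigma Y.$$
It acts compatibly on the tower. Stably the pinch map is the diagonal. So on the $d$-th layer, $\theta$ is induced by the $\Sigma_d$-equivariant composite
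$$E^{\wedge d}\longrightarrow\bigvee_{S}E^{\wedge d}\longrightarrow E^{\wedge d}$$
of the diagonal and the fold, where $S$ runs over the $i$-element subsets of $\{1,\dots,d\}$. Non-equivariantly this is multiplication by $\binom di$, which is a $p$-local equivalence. Thus $\theta$ acts bijectively on the finite group $\pi_N(D_d(\Sigma Y))$, and therefore on its image in $\pi_N(P_d(\Sigma Y))$. It follows that $\theta$ is injective on $F^d/F^{d+1}$.

Since $\gamma$ is a suspension, the pinch map sends it to the sum of its images under the two wedge inclusions. These lie in the two factors with $|w|=1$, on which $\epsilon$ is constant because $0<i<d$. So $\theta(\gamma)=0$, and hence $\gamma\in F^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suspBound}]
Suppose that $\gamma\in F^{p^k}$ is a suspension class. Then $m\gamma$ is a suspension class in $F^{p^k+1}$ by Lemma \ref{raise}. Repeated use of Lemma \ref{ppower} places it in $F^{p^{k+1}}$. By induction, $m^k\gamma\in F^{p^k}$ for every suspension class $\gamma$ and every $k$.

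Take $k=\lceil\log_pN\rceil$. Then $F^{p^k}=0$, so the order of $\gamma$ divides $p^{\nu k}\leq(pN)^\nu$. For the last statement, note that the evaluation map $\Sigma\Omega Z\to Z$ sends the group of suspension classes onto $\pi_N(Z)$.
\end{proof}

\subsection{Torsion complexes}

Torsion in the loop space homology of such complexes was studied by Levi \cite{Lev}. We need the following stable statement.

\begin{lemma}\label{stableOrder}
If $Z$ is a torsion complex, then the identity of $\Sigma^\infty\Omega Z$ has finite order.
\end{lemma}

\begin{proof}
Let $R$ be the ring spectrum $\Sigma^\infty_+\Omega Z$. Pulling the path fibration back over the cells of $Z$ builds the sphere spectrum $S$ from finitely many shifted copies of $R$. So the fibre $I\simeq\Sigma^\infty\Omega Z$ of the augmentation $R\to S$ is a finite cell $R$-module. The homotopy groups of $I$ are finite. By induction over the cells of the source, the group of homotopy classes of $R$-module maps $I\to I$ is finite. In particular the identity has finite order.
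\end{proof}

\begin{corollary}\label{torsionCase}
If $Z$ is a torsion complex, there is a $\nu$ with $\exp_p(\pi_N(Z))\leq(pN)^\nu$ for all $N\geq 2$. One may take $\nu=0$ for all but finitely many $p$. \qed
\end{corollary}

\subsection{Elliptic complexes}

We now relate an elliptic complex to a torsion complex, using fibrations whose fibre or base is a sphere. Rational versions of these operations are standard; see for example \cite{GHS}. We use Sullivan and Lie models as in \cite{FHT}, and do not distinguish a finite complex from a space of the same homotopy type.

\begin{lemma}\label{euler}
Let $X$ be a finite complex and let $\chi\in H^{2i}(X;\Z)$, where $i\geq1$. Some nonzero multiple of $\chi$ is the Euler class of a complex vector bundle of rank $i$.
\end{lemma}

\begin{proof}
The Chern classes give a map $BU(i)\to\prod_{j\leq i}K(\Z,2j)$ whose fibre has finite homotopy groups. Pull it back to $E\to K(\Z,2i)$ along the inclusion of the last factor.

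For a prime $\ell$, the mod $\ell$ cohomology of $K(\Z,2i)$ is generated by the fundamental class under products and Steenrod operations. So the self-map of degree $\ell$ is zero on reduced mod $\ell$ cohomology. By induction on the order, the self-map of degree $|A|$ is zero on $\rH^*(K(\Z,2i);A)$ for every finite abelian group $A$.

We may therefore kill the obstructions one at a time, and find a self-map of $K(\Z,2i)$ of nonzero degree which lifts to any given stage of the Moore--Postnikov tower of $E\to K(\Z,2i)$. Choose a stage beyond the dimension of $X$, and compose with $\chi$.
\end{proof}

\begin{lemma}\label{makeOdd}
Let $X$ be as in Theorem \ref{elliptic}. There is a finite composite $X_1\to X$ of bundles with odd spheres as fibres, such that $X_1$ is simply connected and $\pi_*(X_1)\otimes\Q$ is concentrated in odd degrees.
\end{lemma}

\begin{proof}
Choose an even $D$ such that $\pi_j(X)\otimes\Q=0$ for $j>D$. Suppose that $H^{2i}(X;\Q)\neq0$ with $i\geq1$. By Lemma \ref{euler} there is an $S^{2i-1}$-bundle over $X$ whose Euler class is rationally nonzero. When $i=1$ we take the Euler class to be primitive, so the total space is always simply connected. By the Gysin sequence, passing to the total space lowers the $2i$-th Betti number by one and leaves the lower even Betti numbers unchanged.

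After finitely many steps we reach $X_1$ with $\rH_j(X_1;\Q)=0$ for all even $j\leq D$. The minimal Lie model of $X_1$ is free on the desuspension of $\rH_*(X_1;\Q)$, so it is zero in odd degrees below $D$. Thus $\pi_j(X_1)\otimes\Q=0$ for even $j\leq D$. For even $j>D$ this group injects into $\pi_j(X)\otimes\Q=0$, since odd spheres have no even rational homotopy.
\end{proof}

\begin{lemma}\label{trade}
Let $X$ be a simply connected finite complex with minimal Sullivan model $(\Lambda V,d)$, where $V$ has a finite basis of elements of odd degree. Suppose that a basis element $v$, of degree $2k-1$, occurs in the differential of no basis element. Then there is a fibration $X\to X'\to S^{2k}$ in which $X'$ is a simply connected finite complex. The minimal model of $X'$ is obtained by replacing $v$ with a generator $w$ of degree $4k-1$, with $dw=(dv)^2$.
\end{lemma}

\begin{proof}
Let $|u|=2k$, and define a derivation $d'$ of $\Lambda(u,w)\otimes\Lambda V$ by
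$$d'u=0,\qquad d'w=u^2,\qquad d'v=dv-u,$$
with $d'=d$ on the other basis elements. The hypothesis on $v$ makes $d'$ a differential. This algebra models a fibration over $S^{2k}$ with fibre $X_\Q$. That fibration is classified by an element of $\pi_{2k-1}(\mathrm{aut}_1X_\Q)$, where $\mathrm{aut}_1$ denotes the identity component of the space of self-maps.

Since $X$ is finite, this group is $\pi_{2k-1}(\mathrm{aut}_1X)\otimes\Q$ \cite[Chapter II]{HMR}. So a nonzero multiple of the classifying element comes from a fibration $X\to X'\to S^{2k}$. Taking a multiple amounts to pulling back along a rational self-equivalence of $S^{2k}$, so our algebra is a model for $X'$. Dividing out the contractible subalgebra $\Lambda(v,d'v)$ sets $u=dv$ and gives the stated minimal model. The space $X'$ is simply connected and finite because the base and fibre are.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
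All the spaces below are elliptic, so their homotopy groups are finite in large degrees. It is enough to prove the bound in those degrees. By Lemma \ref{makeOdd} and Theorem \ref{spheres}, it is enough to prove it for $X_1$. Let $n$ be the dimension of $X_1$.

Call a generator of a minimal model \emph{settled} if it has degree greater than $n$, has zero differential, and occurs in the differential of no generator. By minimality, an unsettled generator $v$ of largest degree satisfies the hypothesis of Lemma \ref{trade}, and so does the generator which replaces it. Apply that lemma $s$ times. The resulting generator has degree $2^s(|v|+1)-1$ and differential $(dv)^{2^s}$. Since $dv$ is nilpotent in the exterior algebra $\Lambda V$, this generator is settled for large $s$. Generators which were settled remain so.

After finitely many applications of Lemma \ref{trade} we therefore have a map $X_1\to X_2$ to a simply connected finite complex whose generators are all settled. This map is a composite of fibre inclusions of fibrations over spheres. By Theorem \ref{spheres}, the $p$-torsion in its kernel on $\pi_N$ has exponent at most some constant $C'$ for all large $N$.

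The groups $\rH_j(X_2;\Z)$ are finite for $j\leq n$. So the $n$-th stage of a homology decomposition of $X_2$ \cite[Theorem 4H.3]{Hat} is a torsion complex $Z$ with an $n$-connected map $Z\to X_2$. The map $X_1\to X_2$ factors through $Z$ up to homotopy. Corollary \ref{torsionCase} now gives
$$\exp_p(\pi_N(X_1))\leq C'\exp_p(\pi_N(Z))\leq C'(pN)^\nu$$
for all large $N$.
\end{proof}

\section{Operators on $K$-homology}\label{opSection}

From now on $p$ and $X$ are as in Theorem \ref{hyperbolic}, and we use the notation of Section \ref{Kprelims}. The aim of this section is to construct the operators $a$ and $b$ described in the introduction.

\subsection{The ring of matrix coefficients}

By a \emph{lattice} we mean a finite tensor product of copies of
$$\rK_0(X),\qquad \rK_1(X),\qquad \pi_2(K),\qquad \pi_{-2}(K),$$
with the diagonal action of $\psi$. Let $L$ be the direct sum of these four modules. Lattices are finitely generated and free over $\Zloc$. Rationally $\psi$ is diagonalizable on them, and its eigenvalues are integer powers of $g$. By the K\"unneth theorem, each $\rK_n(X^{\wedge k})$ is a direct sum of lattices, and every lattice occurs as such a summand for some $n$ and some $k\geq0$.

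For a lattice $M$, an element $v\in M$ and a linear map $\varphi:M\to\Zloc$, define $f_{\varphi,v}:\Z\to\Zloc$ by $f_{\varphi,v}(t)=\varphi(\psi^tv)$. Let $B$ be the $\Zloc$-span of all these functions. It is a commutative ring, generated by finitely many matrix coefficients of $L$. Writing $u(t)=g^t$, we have
$$\Zloc[u^{\pm1}]\subset B\subset\Q[u^{\pm1}].$$
Let $B_m$ be the intersection of $B$ with the rational span of the $u^i$ with $|i|\leq m$. It is finitely generated, because its elements are determined by their values at $0,\dots,2m$. Each $B_{m+1}/B_m$ is torsion-free, so $B$ is free. Put $\Bbar=B/pB$, and let $\varepsilon$ denote evaluation at $0$.

A function $c:\Z\to\Q$ acts on $\Q[u^{\pm1}]$ by $cu^i=c(i)u^i$. It acts on any sum of rationalized lattices by multiplying the $g^i$-eigenspace of $\psi$ by $c(i)$, and this action commutes with all $\psi$-equivariant linear maps. Note that $cf_{\varphi,v}=f_{\varphi,cv}$.

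Let $\Ops$ be the commutative ring of those $c$ which preserve every lattice. It acts on $B$. It contains $\psi$, which acts on $B$ by the ring automorphism $(\psi f)(t)=f(t+1)$. We have $\varphi(cv)=\varepsilon(cf_{\varphi,v})$, so $c$ lies in $\Ops$ exactly when $\varepsilon c$ takes values in $\Zloc$ on $B$. Hence $c\mapsto\varepsilon c$ gives isomorphisms
\begin{equation}\label{duality}
\Ops\cong\mathrm{Hom}(B,\Zloc),\qquad \Ops/p\Ops\cong\mathrm{Hom}(\Bbar,\Fp).
\end{equation}

\begin{lemma}\label{linalg}
\begin{enumerate}
\item Let $c,c_1,\dots,c_k\in\Ops$. If $c$ vanishes on the intersection of the kernels of the $c_s$ on $\Bbar$, then $c\in p\Ops+\sum_sc_s\Ops$.
\item Every nonzero $\Ops$-stable subspace of $\Bbar$ contains some $u^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the functional $\varepsilon c$ on $\Bbar$ factors through $(c_1,\dots,c_k):\Bbar\to\Bbar^{k}$. By \eqref{duality} it equals $\sum_s\varepsilon h_sc_s$ for some $h_s\in\Ops$, and then $c-\sum_s h_sc_s\in p\Ops$.

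For (2), filter $B_m$ by its intersections with the rational spans of $u^{-m},\dots,u^i$. This gives an $\Ops$-stable complete flag in $B_m/pB_m$, and $c$ acts on the $i$-th quotient by $c(i)$. Take $m$ large, and intersect the given subspace with the first stage of the flag that meets it nontrivially. We obtain $f\neq0$ with $cf=c(i)f$ for all $c\in\Ops$. Then $\varepsilon c(f-\varepsilon(f)u^i)=0$ for all $c$, so $f=\varepsilon(f)u^i$ by \eqref{duality}.
\end{proof}

We also need an identity for derivations. The case $i=1$ is classical.

\begin{lemma}\label{derivation}
Let $\xi$ be a derivation of a commutative $\Fp$-algebra. For every element $f$ and every $i\geq1$,
$$\xi^{p^i-1}(f^{p-1}\xi f)=f^{p-1}\xi^{p^i}f-(\xi^{p^{i-1}}f)^p.$$
\end{lemma}

\begin{proof}
It suffices to work modulo $p$ in the polynomial ring $\Z[f,\xi f,\xi^2f,\dots]$. There the left side is
$$\frac1p\,\xi^{p^i}(f^p)=\frac1p\sum_{n_1+\dots+n_p=p^i}\binom{p^i}{n_1,\dots,n_p}(\xi^{n_1}f)\cdots(\xi^{n_p}f).$$
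Group the non-constant tuples into their orbits under cyclic permutation. Each orbit has size $p$, which cancels the factor $1/p$. The multinomial coefficient is divisible by $p$ except on the orbit of $(p^i,0,\dots,0)$, which gives the first term on the right. The constant tuple has coefficient
$$\frac1p\prod_{k=1}^p\binom{kp^{i-1}}{p^{i-1}}=(p-1)!\prod_{k=1}^p\binom{kp^{i-1}-1}{p^{i-1}-1}\equiv-1\pmod p,$$
which gives the second.
\end{proof}

\subsection{Construction of the operators}

\begin{theorem}\label{operators}
For every $r\geq1$ there are $a,b\in\Ops$ with $(\psi-1)a=p^rb$ and $ab\notin p\Ops$.
\end{theorem}

\begin{proof}
Put $a_0=1$ and $b_0=\psi-1$. We construct $a_r,b_r\in\Ops$ with $(\psi-1)a_r=p^rb_r$ by induction. Write $A_r\subset\Bbar$ for the intersection of the kernels of $b_0,\dots,b_{r-1}$; it is $\Ops$-stable. For $r\geq1$ we will arrange the following.
\begin{enumerate}
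\item[(i)] $A_r$ is a subring over which $\Bbar$ is integral.
\item[(ii)] The operator $a_r$ on $\Bbar$ is $A_r$-linear, with image $A_r$.
\item[(iii)] The operator $b_r$ is nonzero on $A_r$.
\end{enumerate}
Conditions (ii) and (iii) show that $a_rb_r$ is nonzero on $\Bbar$, which proves the theorem.

Given (i), condition (ii) holds as soon as $a_r$ is nonzero on $\Bbar$, is $A_r$-linear, and takes values in $A_r$. Indeed, its image is then an ideal of $A_r$, and contains some $u^i$ by Lemma \ref{linalg}. This element is a unit of $\Bbar$, and hence of $A_r$ by integrality.

\medskip
\noindent\emph{The case $r=1$.} Let $n$ be the order of $\psi$ on $L/pL$. This is also its order on $\Bbar$. Put
$$a_1=1+\psi+\dots+\psi^{n-1},\qquad b_1=\frac{\psi^n-1}{p}.$$
The ring $A_1$ consists of the fixed points of an automorphism of finite order, so (i) holds. The operator $a_1$ is $A_1$-linear with values in $A_1$. Since $\psi^n=1+pb_1$ is a ring map, $b_1$ is a derivation of $\Bbar$.

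We claim that $b_1\notin p\Ops$. Otherwise $\psi^n\equiv1\pmod{p^2}$ on $L$. Then $g^n\equiv1\pmod{p^2}$, so $p(p-1)$ divides $n$, and the eigenvalues of $\psi^{n/p}$ lie in $1+p\Zloc$. On the $p$-adic completion of $L$, the series $\exp(\frac1p\log\psi^n)$ converges to an operator congruent to $1$ mod $p$. It agrees with $\psi^{n/p}$ on every eigenvector of $\psi$, so the two are equal. This contradicts the definition of $n$.

By \eqref{duality} there is $f\in\Bbar$ with $\varepsilon(b_1f)\neq0$. After subtracting a constant we may assume that $\varepsilon(f)=0$. The ring maps $\varepsilon\psi^t:\Bbar\to\Fp$, for $0\leq t<n$, are distinct. By the Chinese remainder theorem there is $h\in\Bbar$ with $\varepsilon(h)=1$ and $\varepsilon\psi^t(h)=0$ for $0<t<n$. Then
$$\varepsilon\big(b_1a_1(fh^2)\big)=\sum_{t=0}^{n-1}\varepsilon\psi^t\big(h^2\,b_1f+2fh\,b_1h\big)=\varepsilon(b_1f)\neq0.$$
This proves (ii) and (iii).

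\medskip
\noindent\emph{The inductive step.} Suppose that the construction is complete up to some $r\geq1$. Whenever $(\psi-1)a_s=p^sb_s$, commutativity of $\Ops$ gives
\begin{equation}\label{swap}
(\psi-1)F=p^sF'\quad\Longrightarrow\quad b_sF=a_sF'\qquad\text{for } F,F'\in B.
\end{equation}
By (ii), each $f\in A_r$ has a lift of the form $\tilde f=a_rh$ with $h\in B$. Put $\dot f=b_rh$, and let $\xi$ be the restriction of $b_r$ to $A_r$. Then
$$\psi\tilde f=\tilde f+p^r\dot f\ \text{ in } B,\qquad a_r\dot f=\xi f\ \text{ in }\Bbar.$$
Apply \eqref{swap} to the product of the lifts of $f_1,f_2\in A_r$. Using (ii), we get
$$\xi(f_1f_2)=a_r(f_1\dot f_2+f_2\dot f_1)=f_1\,\xi f_2+f_2\,\xi f_1.$$
So $\xi$ is a derivation of $A_r$. Its kernel $A_{r+1}$ is a subring containing all $p$-th powers of elements of $A_r$. This proves (i) for $r+1$.

By (i) and the Artin--Tate lemma, $A_r$ is a finitely generated algebra. Its generators lie in a finite dimensional $\xi$-stable subspace, on which the derivations $\xi,\xi^p,\xi^{p^2},\dots$ are linearly dependent. A derivation which vanishes on generators is zero. So there is a nonzero polynomial $R(z)=\sum_{i\geq0}\kappa_iz^{p^i}$ over $\Fp$ with $R(\xi)=0$. Choose one of least degree, and put
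$$Q(z)=R(z)/z,\qquad R^\flat(z)=\sum_{i\geq1}\kappa_iz^{p^{i-1}}.$$
By (iii), the degree of $R$ is at least $p$. Hence $R^\flat\neq0$, and $R^\flat(\xi)\neq0$ by minimality.

Lift the $\kappa_i$ to integers. By Lemma \ref{linalg} there are $b_{r+1},h_0,\dots,h_{r-1}\in\Ops$ with
$$R(b_r)=pb_{r+1}+\sum_{s<r}b_sh_s.$$
Define
$$a_{r+1}=a_rQ(b_r)-\sum_{s<r}p^{r-s}a_sh_s.$$
Then $(\psi-1)a_{r+1}=p^rR(b_r)-p^r\sum_{s<r}b_sh_s=p^{r+1}b_{r+1}$. On $\Bbar$ we have $a_{r+1}=Q(\xi)a_r$, which is $A_{r+1}$-linear and takes values in $A_{r+1}$.

It remains to see that the new operators do not vanish. Let $f\in A_r$. Since $p$ is odd,
$$(\psi-1)\tilde f^{\,p}\equiv p^{r+1}\tilde f^{\,p-1}\dot f\pmod{p^{r+2}B}.$$
By \eqref{swap}, condition (ii) and Lemma \ref{derivation}, we have in $\Bbar$
$$b_{r+1}(f^p)=a_{r+1}(f^{p-1}\dot f)=Q(\xi)(f^{p-1}\xi f)=f^{p-1}R(\xi)f-(R^\flat(\xi)f)^p=-(R^\flat(\xi)f)^p.$$
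The image of $R^\flat(\xi)$ is nonzero and $\Ops$-stable. By Lemma \ref{linalg} we may choose $f$ so that $R^\flat(\xi)f$ is some $u^i$. The displayed element is then nonzero. Since $f^p\in A_{r+1}$, this proves (ii) and (iii) for $r+1$.
\end{proof}

\section{Main construction}\label{mainSection}

We now prove Theorem \ref{hyperbolic}. Theorem \ref{operators} will give one $\Zpr$-summand in the stable homotopy of some smash power $X^{\wedge k}$. We map exponentially many suspended copies of $X^{\wedge k}$ into $\Omega\Sigma X$, and use the operator $a$ to show that the resulting classes still generate a summand. Spaces, spectra and maps are localized at $p$.

\subsection{Samelson products}

\begin{lemma}\label{copies}
Fix $k\geq0$. There is a constant $C$ such that, for every sufficiently large $\ell$, there are an integer $m$ with $\ell\leq m\leq C\ell$ and a map
$$\mu:\bigvee_{2^\ell}X^{\wedge k}\wedge S^m\longrightarrow\Omega\Sigma X$$
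which is injective on mod $p$ homology.
\end{lemma}

\begin{proof}
Let $H=\rH_*(X;\Fp)$, so that $H_*(\Omega\Sigma X;\Fp)$ is the tensor algebra $T(H)$. Stably, $X$ has a cell structure with one cell for each element of a basis of $H$. Let $x$ and $y$ correspond to the first two cells, with $|x|\leq|y|$. In the smash square of this two-cell complex, the attaching maps of the two middle cells agree up to sign. So for a suitable sign the class
$$\sigma=x\otimes y\pm y\otimes x$$
is stably spherical in $X\wedge X$. Hence $x\otimes\sigma$ and $\sigma\otimes x$ are stably spherical in $X^{\wedge3}$. These two classes have the same degree and are linearly independent.

By the Hurewicz theorem, $x$ is spherical in $\Omega\Sigma X$. If $|x|$ is odd, then so is $x^2=\frac12[x,x]$. Let $\omega$ be a homotopy class with Hurewicz image $x^\delta$, where $\delta=1$ if $|x|$ is even and $\delta=2$ otherwise. Put $h=k+3\ell+1$, and let $j=\delta p^i$ be the least number of this form with $j>h$. Let $c=j|x|$.

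Start with the inclusion $X\to\Omega\Sigma X$. Take its Samelson product $p^i$ times with $\omega$, and then $h$ times with the inclusion of $X$. This gives a map
$$G:X^{\wedge h}\wedge S^c\wedge X\longrightarrow\Omega\Sigma X.$$
Filter $T(H)$ by powers of the augmentation ideal. The elements of $H$ are primitive in the associated graded Hopf algebra, so there Samelson products induce graded commutators. Also $\ad(x^\delta)^{p^i}=\ad(x^j)$. Hence for $w=v_1\otimes\dots\otimes v_h\in H^{\otimes h}$ and $v\in H$,
$$G_*(w\otimes v)=\ad_w(x^jv-vx^j)+\text{longer words},\qquad\text{where }\ \ad_w=\ad(v_1)\cdots\ad(v_h).$$

We claim that $w\mapsto\ad_w(x^jy-yx^j)$ is injective on $H^{\otimes h}$. For a monomial $w$, the expansion consists of $w(x^jy-yx^j)$ and of terms $\pm w'(x^jy-yx^j)w''$ in which $w''$ is a nonempty word of length less than $j$. The only monomial here which ends in exactly $j$ copies of $x$ is $wyx^j$, and it has coefficient $-1$. This proves the claim.

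Let $\tau$ be one of the $2^\ell$ tensor products of $\ell$ factors, each equal to $x\otimes\sigma$ or $\sigma\otimes x$. For large $\ell$, each of our three stably spherical classes is represented by a map of spaces after smashing with $S^c$. Applying these maps one after another, with the same copy of $S^c$, represents $\tau\otimes\sigma$ by a map $S^m\to X^{\wedge(3\ell+2)}\wedge S^c$. Here
$$m=c+\ell(2|x|+|y|)+|x|+|y|$$
is independent of $\tau$, and lies between $\ell$ and a constant multiple of $\ell$.

Smash this map with $X^{\wedge k}$ and compose with $G$, to get $\mu_\tau:X^{\wedge k}\wedge S^m\to\Omega\Sigma X$. The term $y\otimes x$ of $\sigma$ contributes only longer words, because $x^jx-xx^j=0$. So for $z\in H^{\otimes k}$,
$$(\mu_\tau)_*(z)=\pm\,\ad_{z\otimes\tau\otimes x}(x^jy-yx^j)+\text{longer words}.$$
The tensors $\tau$ are linearly independent. By the claim, the wedge sum $\mu$ of the $\mu_\tau$ is injective on homology.
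\end{proof}

\subsection{The $e$-invariant}

We use the following form of Adams' $e$-invariant \cite{Ada}. Let $Z$ be a spectrum with $K_*(Z)$ torsion-free, and let $\alpha\in\pi_{N-1}(Z)$ be a torsion class. Choose a preimage of $\alpha$ under the Bockstein $\pi_N(Z;\Q/\Zloc)\to\pi_{N-1}(Z)$, and lift its Hurewicz image to $z\in K_N(Z)\otimes\Q$. Hurewicz images are fixed by $\psi$, so $(\psi-1)z$ lies in $K_N(Z)$. Put
$$e(\alpha)=(\psi-1)z\ \in\ K_N(Z)/(\psi-1)K_N(Z).$$
The choices change $z$ by an element of $K_N(Z)$ and by a rational Hurewicz image. So $e$ is a well-defined homomorphism on the torsion subgroup. It is natural in $Z$ and commutes with suspension.

\begin{lemma}\label{detect}
Let $a$ be as in Theorem \ref{operators}, and let $t$ be a multiple of $(p-1)p^{2r}$. For spectra $Z$ whose $K$-homology groups are direct sums of lattices, the formula $\lambda=a\beta^{-t}e$ defines a homomorphism
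$$\lambda:\mathrm{Tors}\,\pi_{N+2t-1}(Z)\longrightarrow K_N(Z)/p^r.$$
It is natural in $Z$ and commutes with suspension.
\end{lemma}

\begin{proof}
Since $g^t\equiv1\pmod{p^{2r}}$, multiplication by $\beta^{-t}$ commutes with $\psi$ modulo $p^r$. Also $a(\psi-1)=p^rb$ vanishes modulo $p^r$. So $\lambda$ is well defined. It is natural because $a$ commutes with all $\psi$-equivariant maps.
\end{proof}

\subsection{Proof of Theorem \ref{hyperbolic}}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Fix $r$, and take $a$ and $b$ from Theorem \ref{operators}. Since $ab\notin p\Ops$, there are a smash power $W=X^{\wedge k}$ and a class $v\in\rK_n(W)$ such that $abv$ is nonzero mod $p$.

We have $(\psi-1)av=p^rbv$, so the reduction of $av$ mod $p^r$ is fixed by $\psi$. By Theorem \ref{realize}, there is a positive multiple $t$ of $(p-1)p^{2r}$ such that $\beta^tav$ is the Hurewicz image of a class in $\pi^S_{n+2t}(W;\Zpr)$. Let $\alpha\in\pi^S_{n+2t-1}(W)$ be the Bockstein of that class. Then $p^r\alpha=0$, and $e(\alpha)$ is represented by
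$$(\psi-1)\frac{\beta^tav}{p^r}=\beta^t\Big(bv+\frac{g^t-1}{p^r}\,\psi av\Big)\equiv\beta^tbv\pmod{p^r}.$$
Hence $\lambda(\alpha)=abv$.

Now let $\ell$ be large, and let $\mu=\bigvee_\tau\mu_\tau$ be the map of Lemma \ref{copies}. Its source and target have torsion-free homology, so their Atiyah--Hirzebruch spectral sequences collapse. Therefore $\mu$ is injective on $\rK_*(-)/p$.

By the Freudenthal theorem, $\alpha$ is represented by a class in $\pi_{m+n+2t-1}(W\wedge S^m)$ which is killed by $p^r$. Composing it with the $\mu_\tau$ gives a homomorphism
$$\iota:(\Zpr)^{2^\ell}\longrightarrow\mathrm{Tors}\,\pi_{m+n+2t-1}(\Omega\Sigma X).$$
By the James splitting, the reduced $K$-homology groups of $\Omega\Sigma X$ are direct sums of lattices. We may therefore stabilize and apply $\lambda$. By Lemma \ref{detect}, the composite $\lambda\iota$ sends the generators to the classes $(\mu_\tau)_*(abv)$ in the free $\Zpr$-module $\rK_{m+n}(\Omega\Sigma X)/p^r$. These classes are linearly independent mod $p$. So $\lambda\iota$ is split injective, and hence so is $\iota$.

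The torsion subgroup of a finitely generated $\Zloc$-module is a direct summand. Thus $\pi_{m+n+2t}(\Sigma X)$ has at least $2^\ell$ summands isomorphic to $\Zpr$. The integers $n$ and $t$ do not depend on $\ell$, and $m\leq C\ell$. Since this holds for every large $\ell$,
$$\liminf_N\frac{\ln(t_N)}{N}\geq\frac{\ln 2}{C}>0,$$
and $\Sigma X$ is $\Zpr$-hyperbolic.
\end{proof}

\end{document}
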